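\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\cut}{\mathrm{cut}}

\begin{document}

\title{Multiple-Source Multiple-Sink Maximum Flow in Directed Planar Graphs in Linear Time for Capacities up to $n^{1/\log\log n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A maximum flow from a set of sources to a set of sinks in an $n$-node directed planar graph can be found in $O(n)$ expected time when the capacities are integers bounded by $n^{O(1/\log\log n)}$. For polynomially bounded integer capacities, the same algorithm takes $O(n\log\log n)$ expected time.
\end{abstract}

\section{Introduction}
We consider maximum flow with multiple sources and sinks (MSMS) in the following form.
\begin{itemize}
\item {\em Input:} an $n$-node directed planar graph with arc capacities in $\{0,\dots,U\}$, where $U\ge2$, and disjoint node sets $S$ and $T$.
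\item {\em Output:} a feasible $S$-to-$T$ flow of maximum value.
\end{itemize}
The model is the word RAM with words of $\Theta(\lambda)$ bits, where $\lambda=\log(nU)$.

\begin{theorem}\label{thm:main}
MSMS can be solved exactly in expected time
\[
O\Bigl(n+n\cdot\min\Bigl\{1,\frac{\log U}{\log n}\Bigr\}\cdot\log\log (nU)\Bigr).
\]
This is $O(n)$ for $U\le n^{O(1/\log\log n)}$, $o(n\log\log n)$ for $U\le n^{o(1)}$, and $O(n\log\log n)$ for $U\le 2^{\log^{O(1)}n}$.
\end{theorem}

The problem goes back to Miller and Naor~\cite{MN}. Nussbaum~\cite{Nus} solved it in $O(n^{1.5}\log^2n)$ time and Mozes~\cite{Moz} in $O(n^{1.5}\log n)$ time. Borradaile, Klein, Mozes, Nussbaum and Wulff-Nilsen~\cite{BKMNW} reached $O(n\log^3n)$, which Gawrychowski and Karczmarz~\cite{GK} lowered to $O(n\log^3n/(\log\log n)^2)$. These algorithms allow real capacities. For integer capacities, Wice's recent algorithm for general graphs~\cite{Wice} gives $n\lambda^{O(1)}$ expected time. With one source and one sink, the standard bounds are $O(n\log n)$ for directed graphs~\cite{BK} and $O(n\log\log n)$ for undirected graphs~\cite{INSW}. Linear time is known there if the two share a face~\cite{Has,HKRS} or if $U$ is constant~\cite{EK}.

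Like~\cite{Nus,Moz,BKMNW}, we combine solved pieces by resolving the excess on their common boundary. We represent a piece by dual distances between its boundary faces~\cite{FR} and, as in~\cite{INSW}, compute these only at polylogarithmic scale. There are two main ingredients. The first merges pieces of total boundary size $s$, excess included, in $O(s^2)$ time, and is organized so that table lookup speeds it up by the number of capacities that fit in $\log n$ bits. The second replaces the residual network of a piece by an approximation of size near-linear in its boundary. Large merges thereby become minimum-cost flow problems small enough for the algorithm of~\cite{Wice}, which is our only use of randomness.

\section{Preliminaries}
\subsection{Divisions and Planar Matrices}
A \emph{triangulation} is a simple plane graph whose faces are triangles. Connectivity of a set of triangles refers to the dual graph. A \emph{disc} is a set $X$ of triangles such that both $X$ and its complement are nonempty and connected. It is bounded by a simple cycle $\partial X$.

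For a triangulation with $n$ triangles, the algorithm of Klein, Mozes and Sommer~\cite{KMS} gives each of the following in $O(n)$ time.
\begin{itemize}
\item[(D1)] An \emph{$r$-division}: a partition of the triangles among $O(1+n/r)$ connected subgraphs, called regions, of size $O(r)$. Each region shares $O(\sqrt r)$ \emph{boundary vertices} with other regions, and these lie on $O(1)$ of its faces.
\item[(D2)] Partitions $\Pi_0,\Pi_1,\dots$ of the triangles, from singletons up to a single class. The partition $\Pi_j$ has $O(n/4^j)$ classes. Each is bounded by $O(2^j)$ edges and, for $j>0$, is a union of $O(1)$ classes of $\Pi_{j-1}$.
\end{itemize}
To obtain (D2), take the rootmost regions of their binary decomposition tree that have at most $4^j$ vertices and at most $c2^j$ boundary vertices, for a large constant $c$. There are $O(n/4^j)$ of them because the tree admits a $4^j$-division. Every three generations shrink both vertex counts by a factor $3/4$, up to separators of size $O(2^j)$. So consecutive levels are $O(1)$ generations apart.

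Draw a strongly connected digraph with no negative cycle in a closed disc, without crossings, with some vertices, the \emph{ports}, on the rim. We call the matrix $M$ of distances between ports a \emph{planar matrix}. If ports $p,q,r,s$ occur in this cyclic order, in either direction, then a $p$-to-$r$ path meets a $q$-to-$s$ path, so
\begin{equation}\label{eq:monge}
M[p,r]+M[q,s]\ge M[p,s]+M[q,r].
\end{equation}
We use two known consequences. Both need only constant-time access to entries.
\begin{itemize}
\item[(M1)] A $k\times k$ planar matrix can be preprocessed in $k\log^{O(1)}k$ time so that its minimum over a product of two disjoint cyclic intervals is found in $\log^{O(1)}k$ time~\cite{KMNS}.
\item[(M2)] Let a digraph be a union of cliques whose lengths are nonnegative planar matrices of total dimension $N$, and of $O(N)$ further nonnegative arcs. Single-source distances can be found in $N\log^{O(1)}N$ time~\cite{FR,KMNS}.
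\end{itemize}

\subsection{Flow}
Every edge has two darts, each with a capacity, which is zero if there is no such arc. A \emph{pseudoflow} is an antisymmetric function on darts that is bounded by the capacities. A dart is \emph{residual} if its flow is below its capacity.

We first normalize the input in $O(n)$ time. Give capacity zero to arcs that enter $S$ or leave $T$. Saturate the arcs from $S$ to $T$ and set them aside. Triangulate the graph with zero-capacity edges, and join a new node $\rho$ to the three nodes of some face by zero-capacity edges. Replace each node of degree above three by a balanced tree of degree-three nodes. Both darts of a tree edge get the total capacity of the original edges on the side of the tree that has fewer of them. The result is the dual of a triangulation $H$ with $O(n)$ triangles, and we identify its nodes with the triangles and its edges with those of $H$. For every $g\ge1$, only $O(n/g)$ edges have a capacity above $gU$.

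Split each edge into two \emph{half-edges}, with the same capacities, at a new \emph{midpoint} $m$. If the edge carries an arc of capacity $c$ out of a source, give $m$ the \emph{supply} $\beta(m)=c$ and give the half-edge at the source capacity zero. Treat an arc into a sink likewise, with $\beta(m)=-c$. Other midpoints have supply zero. The task is now to route as much as possible from the positive supplies to the negative ones.

Our pseudoflows conserve flow at every triangle. The net outflow at $m$ is its \emph{balance} $\beta'(m)$. We say that $m$ has a \emph{surplus} if $\beta'(m)<\beta(m)$, and a \emph{deficit} if $\beta'(m)>\beta(m)$.

\begin{lemma}[{\cite[Section 1.1]{BKMNW}}, using~\cite{KN}]\label{lem:convert}
A pseudoflow with no residual path from a surplus to a deficit can be converted into a maximum flow in $O(n)$ time.
\end{lemma}
To match the statement in~\cite{BKMNW}, attach a source or sink to each $m$ by a saturated arc of capacity $|\beta(m)|$. We also use the following result.

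\begin{theorem}[{Wice~\cite[Theorem 2.1]{Wice}}]\label{thm:wice}
In a digraph with $N$ nodes and arcs, and integer capacities, costs and demands of absolute value at most $C$, a Las Vegas algorithm finds an integral minimum-cost flow in $N\log^{O(1)}(N+C)$ expected time.
\end{theorem}

\subsection{Descriptions of Discs}
The \emph{network} of a disc $X$ consists of its triangles, their half-edges, and the midpoints at the ends of these. The vertices of $\partial X$ are its \emph{ports}. The edges of $\partial X$, or their midpoints, are its \emph{terminals}. Suppose balances have been fixed at all its other midpoints. A \emph{routing} is a pseudoflow in the network with these balances. Its \emph{boundary vector} $x$ lists the flow $x_e$ that enters at each terminal $e$.

For a function $\phi$ on ports and a terminal $e=pq$, read clockwise, put $(\partial\phi)_e=\phi(q)-\phi(p)$. This is the usual representation of planar flow by face potentials~\cite{Has,MN}. A \emph{description} of $X$ is a vector $x^0$ and a planar matrix $M$ such that the boundary vectors are exactly
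\[
x^0+\partial\phi,\qquad\text{where }\phi(q)-\phi(p)\le M[p,q]\text{ for all ports }p,q.
\]
Such a $\phi$ is called \emph{feasible}. Every row of $M$ is feasible. A single triangle is described by $x^0=0$ and the distances along its sides, with the half-edge capacities as lengths.

For feasible $\phi$, replacing $x^0$ by $x^0+\partial\phi$ and $M[p,q]$ by $M[p,q]+\phi(p)-\phi(q)$ gives a description \emph{based at} the boundary vector $x^0+\partial\phi$. Its matrix is nonnegative, and its entries can be computed on demand. All descriptions passed between subroutines are of this kind. For them, $M[p,q]$ is the maximum residual flow from the terminals between $p$ and $q$ to the other terminals.

Let $X$ be partitioned into discs, called \emph{parts}. Boundary vectors of the parts are \emph{compatible} if $x_e+x_{e'}=\beta'(m)$ whenever $e,e'$ are the two copies of a shared midpoint $m$.

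\begin{lemma}\label{lem:glue}
Let the descriptions of the parts be based at compatible vectors, and let $D$ be the union of the cliques given by their matrices. These vectors, restricted to $\partial X$, and the distances in $D$ between the ports of $X$ form a description of $X$. One shortest-path computation in $D$ extends any boundary vector of $X$ to compatible vectors of the parts.
\end{lemma}
\begin{proof}
Two compatible choices differ by a vector that changes sign across each shared edge and sums to zero around each part. The boundaries of the parts form a connected plane graph whose inner faces are the parts. So the difference is $\partial\phi$ for a single function $\phi$ on its vertices, and the constraints on $\phi$ are the arcs of $D$. Values on the ports of $X$ extend to a solution exactly when they respect distances in $D$, and then $\phi(v)=\min_p(\phi(p)+\mathrm{dist}_D(p,v))$ is an extension. The new matrix is planar because the digraph of each part can be drawn inside that part.
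\end{proof}

A network with terminals is \emph{settled} if it has a routing with no residual path from a surplus to a deficit, from a surplus to a terminal, or from a terminal to a deficit. Terminals have no balance yet, so they count as neither surplus nor deficit.

\section{The Algorithm}\label{sec:alg}
Let $\omega=\lceil\lambda\rceil^{c}$ for a large constant $c$, and let $K=\omega^4$. Exponents written $O(1)$ never depend on $c$. An edge is \emph{heavy} if one of its capacities exceeds $K^3U$, so there are $O(n/K^3)$ heavy edges.

An integer is \emph{short} if it has at most $b$ bits, where $b$ is a sufficiently large constant multiple of $\log(KU)$. Put $B=\max\{1,\lfloor\varepsilon\sqrt{(\log n)/b}\rfloor\}$ for a small constant $\varepsilon>0$. We need constantly many polynomial-time operations on $O(B^2)$ short integers packed into $O(1)$ words. Each takes constant time: directly if $B=1$, and otherwise by lookup in a table with $O(\sqrt n)$ entries built in $o(n)$ time, as in~\cite{MP}. Matrices of short integers are stored in $B\times B$ tiles.

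The algorithm uses four subroutines, which are constructed in Section~\ref{sec:sub}.
\begin{itemize}
\item \textsc{Hierarchy}$(X_0)$ takes a disc with $O(\sqrt n)$ terminals in a triangulation of size $n$. In $O(n)$ time it returns a tree of discs, with their boundary cycles. The root is $X_0$, the leaves are triangles, and the children of each node partition it. Let $s(X)$ be the total number of terminals of the children of $X$. Then $\sum s(X)=O(n)$ and $\sum s(X)^2=O(n\log n)$, and each edge is a terminal of $O(\log n)$ nodes. If $X_0$ has three terminals, then for all $k\ge2$,
\begin{equation}\label{eq:sizes}
\sum_{s(X)\le k}s(X)^2=O(n\log k),\qquad \sum_{s(X)>k}s(X)=O(n/k).
\end{equation}
\item \textsc{Merge}$(X)$ takes settled, described children. It fixes the balances between them so that $X$ is settled, and describes $X$. With $s=s(X)$, it takes $O(s^2)$ time. It takes $O(s+s^2/B^2)$ time if $s$ and the capacities at the children's terminals are $(KU)^{O(1)}$. In the same time it can later be \emph{reversed}, which extends a given boundary vector of $X$ to compatible vectors of the children.
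\item \textsc{Settle}$(X)$ takes a partition of $X$ into settled, described parts with $N$ terminals in total. It fixes the balances between them so that $X$ is settled, and returns compatible vectors. It takes $N\lambda^{O(1)}$ expected time.
\item \textsc{Describe}$(X)$ takes a disc with at most $\omega$ terminals, partitioned into $n_X$ triangles and $c_X$ described discs with at most $\omega$ terminals each, together with compatible vectors. It describes $X$. Let $d_X$ be $\omega(1+c_X)$ plus the number of these triangles that have a heavy edge. The time is
\begin{equation}\label{eq:describe}
O\bigl(n_X+n_X(\log K)/B^2\bigr)+\bigl(n_X/\sqrt K+Kd_X\bigr)\,\omega\lambda^{O(1)}.
\end{equation}
\end{itemize}
All balances and descriptions they produce are integral.

\begin{algorithm}
\caption{\textsc{MaxFlow}}\label{alg:main}
\begin{algorithmic}[1]
\STATE normalize the input, and let $X_0$ consist of all triangles except $\rho$
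\STATE compute \textsc{Hierarchy}$(X_0)$ and describe its leaves
\FOR{each internal node $X$, children before parents}
 \IF{all children of $X$ are described and $s(X)\le K$}
  \STATE \textsc{Merge}$(X)$
 \ELSIF{$X$ has at most $\omega$ terminals}
  \STATE \textsc{Settle}$(X)$, with its maximal described descendants as parts
  \STATE reverse the merges below $X$, down to triangles and earlier checkpoints\label{line:down}
  \STATE \textsc{Describe}$(X)$, and call $X$ a checkpoint
 \ENDIF
\ENDFOR
\STATE extend a boundary vector of $X_0$ down to the triangles\label{line:expand}
\STATE convert the resulting pseudoflow by Lemma~\ref{lem:convert}
\end{algorithmic}
\end{algorithm}

A node that passes neither test is \emph{pending}. Its inner balances are fixed by the call to \textsc{Settle} at its nearest ancestor that is a checkpoint. Checkpoints deal with narrow necks of the graph. A long neck can contain so many nodes of the tree that \textsc{Settle} would be too slow on them, and describing the disc behind the neck lets us return to \textsc{Merge}.

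In Line~\ref{line:expand} we reverse \textsc{Merge} at merged nodes. At a checkpoint we apply Lemma~\ref{lem:glue} and (M2) to the vectors that \textsc{Settle} returned.

\subsection{Correctness}
Both \textsc{Merge} and \textsc{Settle} rely on the following criterion.

\begin{lemma}\label{lem:settled}
Form a network from a disjoint union of settled networks by identifying pairs of terminals into a set $W$ of midpoints, and fix their balances. Suppose some routing has no residual path from a surplus in $W$ to a deficit in $W$ or to a terminal, and none from a terminal to a deficit in $W$. Then the new network is settled.
\end{lemma}
\begin{proof}
In a settled network, take a routing that witnesses the definition, and let $A$ be the set residually reachable from the surpluses. It contains no terminal and no deficit, and all darts leaving it are saturated. The net outflow of $A$ is determined by the balances, so these darts are saturated in every routing. The same holds for the darts entering the set that reaches the deficits.

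Hence, in the new network, a residual path from an old surplus stays inside its set $A$, and symmetrically for a path into an old deficit. The hypothesis excludes all other forbidden paths.
\end{proof}

\begin{theorem}
Algorithm~\ref{alg:main} returns a maximum flow.
\end{theorem}
\begin{proof}
A triangle has no inner midpoint, so it is settled. By induction every described node is settled. The root has three terminals, so it is not left pending, and Line~\ref{line:expand} produces a routing of it. The half-edges at these terminals have capacity zero and their supplies are zero. Thus the routing is a pseudoflow in the whole network. As the proof of Lemma~\ref{lem:settled} shows, every routing of a settled network has no residual path from a surplus to a deficit, so Lemma~\ref{lem:convert} applies.
\end{proof}

\subsection{Running Time}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each merge is performed once and reversed at most twice. By~\eqref{eq:sizes}, merges in which no child has a heavy terminal cost $O(n+n(\log K)/B^2)$ in total. There are $O(n(\log n)/K^3)$ other merges, each costing $O(K^2)$, for a total of $O(n)$.

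Group each checkpoint with the pending nodes that it settles. Every node $Y$ in a group has $s(Y)>\omega$: either $s(Y)>K$, or $Y$ has a pending child, which has more than $\omega$ terminals. Every part is a child of a node in the group. By~\eqref{eq:sizes}, the parts in all calls to \textsc{Settle} have $O(n/\omega)$ terminals in total. These calls, and the uses of (M2) in Line~\ref{line:expand}, take $n\lambda^{O(1)}/\omega=O(n)$ expected time.

A lowest node of a group has only described children, so it has $s(Y)>K$. By~\eqref{eq:sizes} there are therefore $O(n/K^2)$ checkpoints. Each triangle and each checkpoint is reached in Line~\ref{line:down} at most once. Hence $\sum n_X=O(n)$ and $\sum d_X=O(\omega n/K^2)$. The second terms in~\eqref{eq:describe} sum to $n\lambda^{O(1)}/\omega=O(n)$.

The total is $O(n+n(\log K)/B^2)$, where $\log K=O(\log\lambda)$ and
\[
1/B^2=O\bigl(\min\{1,(\log U+\log\lambda)/\log n\}\bigr).
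\]
For $U\ge n$ this is the claimed bound. For $U<n$ it is too, since then $(\log\lambda)^2=O(\log n)$.
\end{proof}

\section{The Subroutines}\label{sec:sub}
\subsection{Hierarchy}
Intersect the classes of (D2) with $X_0$ and split them into connected components, called \emph{clusters}. The \emph{holes} of a cluster $Y$ are the components of its complement, other than the one that contains the complement of $X_0$. Let $\widehat Y$ be $Y$ together with its holes. Each hole is a disc, and so is $\widehat Y$. A single triangle has no holes, and neither has $X_0$.

Let $Y$ be a cluster composed of clusters $Y_1,\dots,Y_t$ of the previous level. The \emph{inputs} at $Y$ are the discs $\widehat Y_i$ and the holes of $Y$. The \emph{outputs} are $\widehat Y$ and the holes of the $Y_i$. A connected set disjoint from $Y_i$ lies in one component of the complement of $Y_i$. It follows that any two of these discs are nested or disjoint, and that every output is the disjoint union of the maximal inputs inside it. Each input is used exactly once: by the smallest hole of some $Y_i$ that contains it, or by $\widehat Y$ if there is none.

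Make these inputs the children of the output, identifying the two when there is just one. Every $\widehat Y$ other than a leaf is an output once, every $\widehat Y$ other than $X_0$ is an input once, and every hole is once each. So we obtain the required tree.

The values $s(X)$ of the outputs at $Y$ sum to at most twice the total boundary size of the $Y_i$. Over the clusters within one class of $\Pi_j$ they thus sum to $O(2^j+a)$, where $a$ is the number of terminals of $X_0$ in that class. Level $j$ contributes $O(n/2^j+|\partial X_0|)$ to $\sum s(X)$ and $O(n+|\partial X_0|^2)$ to $\sum s(X)^2$. If $|\partial X_0|=3$, the bound per class is $O(2^j)$, and summing over the $O(n/4^j)$ classes and over $j$ gives~\eqref{eq:sizes}. An edge bounds $O(1)$ inputs at each level.

The construction looks only at edges between clusters. A bottom-up pass finds the clusters and these edges. A top-down pass forms, for each $Y$, the graph whose nodes are the $Y_i$ and the components of the complement of $Y$. The block tree of this graph, rooted at the outer component, gives the holes of each $Y_i$ and the inputs of each output. Boundary edges are put in cyclic order by linking them at their endpoints. Level $j$ takes $O(n/2^j+|\partial X_0|)$ time, for a total of $O(n)$.

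\subsection{Merge}\label{sec:merge}
Najar and Zabokritskiy~\cite{NZ} merge planar distance tables in quadratic time in order to compute feasible prices. Das, Probst Gutenberg and Wulff-Nilsen~\cite{DPW} maintain such tables under arc-length decreases by recording the last update that improved an entry. We use a lazy representation of the latter kind. In addition we must choose the arc lengths as we go, and work on whole tiles.

\paragraph{Three operations.}
We maintain a settled network, initially one child, with a cyclic list of its ports and terminals and a description $(x^0,M)$. Here $M$ may have negative entries. The list is cut open at a cursor, where the following operations take place.
\begin{itemize}
\item \emph{Rotate} moves the cursor one step.
\item \emph{Insert} adds a child, disjointly. It joins a port of the child to a port at the cursor by zero-length arcs in both directions, and splices the child's list in there. This only fixes the additive constant in the child's potential, so the result is a description.
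\item \emph{Glue} identifies two consecutive terminals $e=pp'$ and $e'=p'p''$ that are copies of one midpoint $m$. With $a=x^0_e+x^0_{e'}$, the possible values of $x_e+x_{e'}$ form the interval
\[
\bigl[\,a-M[p'',p],\ a+M[p,p'']\,\bigr].
\]
Let $\beta'(m)$ be the point of this interval nearest to $\beta(m)$, and put $t=\beta'(m)-a$. Remove $p'$ from the list. Add an arc $pp''$ of length $t$ and an arc $p''p$ of length $-t$, which force $\phi(p'')=\phi(p)+t$. Remove $p''$, and subtract $t$ from $x^0$ at the terminal that followed it.
\end{itemize}
The arcs added by Glue join consecutive ports and create no negative cycle, so $M$ stays planar. If $m$ gets a surplus, then $\beta'(m)$ is as large as possible, so no residual path leads from $m$ to a terminal. Deficits are symmetric. By Lemma~\ref{lem:settled} the network stays settled.

A sequence of $O(s)$ operations produces $X$, and it can be listed in $O(s)$ time. Choose a spanning tree of the children, each of whose links is one shared edge. In a first tour of the list, insert each child on reaching its link and glue that edge. By tree--cotree duality, the shared edges not yet glued form trees hanging from $\partial X$. Starting from a terminal of $X$, their copies therefore appear as balanced parentheses, and a second tour glues them.

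Suppose the capacities at the children's terminals are at most $C$. Initially $\sum|x^0_e|=O(sC)$, and each Glue increases this sum by $O(C)$. So every $t$ is $O(sC)$ and every distance is $O(s^2C)$ in absolute value. Under the hypothesis for the faster bound, all numbers are short. For the slower bound we run what follows with $B=1$.

\begin{lemma}\label{lem:stair}
Number the ports $1,\dots,k$ cyclically, and add an arc between $1$ and $k$, in either direction, that creates no negative cycle. If $x<y$ and $M[x,y]$ strictly decreases, then so does $M[x',y']$ for all $x'\le x$ and $y'\ge y$. The transposed statement holds below the diagonal.
\end{lemma}
\begin{proof}
By symmetry let the arc go from $1$ to $k$, with length $\ell$. An entry decreases exactly when $g(x,y):=M[x,y]-M[x,1]-M[k,y]>\ell$. For $y\le x$, inequality~\eqref{eq:monge} for $(x,k,1,y)$ gives $g(x,y)\le-M[k,1]\le\ell$, so nothing decreases there. For $x'\le x<y\le y'$, inequality~\eqref{eq:monge} for $(x,x',1,y)$ and for $(k,x',y,y')$ gives $g(x,y)\le g(x',y)\le g(x',y')$.
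\end{proof}

\paragraph{Batches.}
Give an insertion a weight equal to its number of ports, and the other operations weight one. Insertions of weight above $B$ are done separately. The other operations are grouped into $O(1+s/B)$ consecutive batches of weight $O(B)$.

Cut the list of ports into blocks of $B$ ports, allowing shorter blocks at the two ends. There are $\mu=O(1+s/B)$ blocks. A batch involves only the ports in a \emph{window} $W$ of $O(1)$ blocks at the two ends. We call the other blocks \emph{inner}.

From $M[W,W]$, the relevant supplies and values of $x^0$, and the inserted children, one lookup gives all the decisions of the batch. It also gives the new distances $M'$ among the $O(B)$ window ports and inserted ports. Assembling the lookup key and reading the result take $O(\min\{B,s\})$ time.

New arcs are entered and left only through $W$. Writing $\otimes$ for the min-plus product, inner blocks $p,q$ thus satisfy
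\begin{gather*}
M'[p,q]=\min\{M[p,q],\,C_p\otimes R_q\},\\
C_p=M[p,W]\otimes M'[W,W],\qquad R_q=M[W,q].
\end{gather*}
Distances between an inner block and the ports in or inserted into the window are similar products. Each takes constant time per block.

For each block $p$ we store the tile $(p,p)$ and two stacks. These list the tiles $(p,q)$ for $q>p$ and for $q<p$, with the farthest block on top. A stack item is either an explicit tile, or a run of consecutive blocks labelled by an earlier batch. In a run, tile $(p,q)$ equals $C_p\otimes R_q$ for that batch.

A batch reads the rows of the window by scanning $O(1)$ stacks, and reads and removes its columns at the tops of the stacks. It stores all $C_p$ and $R_q$, and updates the diagonal tiles and the other inner tiles. Finally it cuts the new window into blocks and pushes their tiles explicitly. Apart from the off-diagonal inner tiles, this takes $O(\mu)$ time.

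Consider inner tiles $(p,q)$ with $p<q$; those with $p>q$ are symmetric. Call a tile \emph{touched} if some entry decreases during the batch, and \emph{full} if all do. By Lemma~\ref{lem:stair}, applied to each new arc, both properties persist when $p$ decreases or $q$ increases. Moreover, if $(p,q)$ is touched then $(p-1,q+1)$ is full.

Process the rows $p$ in decreasing order. In the columns where row $p+1$ is full, row $p$ is full too. Remove these columns from its stack without evaluating them. Continue towards the diagonal, evaluating and removing tiles, until one is untouched or none is left. Push the updated tiles back explicitly, followed by one run for the skipped columns.

If $(p,q)$ is evaluated, then $(p+1,q)$ is not a full tile above the diagonal, so $(p+2,q-2)$ is not a touched one. Hence at most two touched tiles are evaluated on each anti-diagonal, and at most one untouched tile in each row. Removals are charged to pushes. A batch thus takes $O(\mu)$ amortized time, besides the work on the lookup key.

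A separate insertion of $k>B$ ports changes no old distance. Its $O(\mu k/B)$ new tiles come from the child's matrix or from sums through the port of attachment, and are pushed explicitly. At the end we write out all tiles and base the description at a row of $M$. The total time is $O(s+s^2/B^2)$.

To reverse the merge, write the given boundary vector as $x^0+\partial\phi$ and go through the batches backwards. For each port $w$ removed in a batch, put $\phi(w)=\min_p(\phi(p)+M'[p,w])$, over the ports $p$ that survive it. The batch has already computed these distances, so this takes $O(\mu)$ lookups. The extended $\phi$ satisfies all constraints of the batch. In the end it gives each child a boundary vector, and the arcs added by Glue make these compatible.

\subsection{Settle}
We first approximate a residual part by a sparse network. Related constructions are known for reachability~\cite{Sub} and for undirected cuts~\cite{CT}. Here an \emph{interval} is a cyclic interval of terminals.

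\begin{lemma}\label{lem:sparse}
Let a disc with $k$ terminals have a description based at $x$, whose entries are multiples of $1/\Delta$ and at most $2^{O(\lambda)}$, where $\Delta\le2^{O(\lambda)}$. In $k\lambda^{O(1)}$ time we can build a network $\Gamma$ on the same terminals such that, for $\alpha=O(\lambda^6)$:
\begin{enumerate}
\item if $y$ is the boundary vector of a flow in $\Gamma$, then $x+y$ is a boundary vector of the disc;
\item if $x+y$ is a boundary vector of the disc, then $y/\alpha$ is the boundary vector of a flow in $\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Scale so that the entries are integers. Fix a routing with boundary vector $x$. For a set $Z$ of terminals, let $\cut(Z)$ be the capacity of a minimum residual cut from $Z$ to the other terminals. This function is nonnegative and submodular, and its values on intervals are the matrix entries. We build a network that realizes every residual boundary vector, and in which the net flow out of any interval $Z$ is at most $\alpha\cut(Z)$. Dividing its capacities by $\alpha$ proves the lemma.

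Halve the list of terminals recursively. Each ordered pair of distinct terminals lies in $I\times J$ for exactly one ordered pair $(I,J)$ of sibling intervals. Fix $(I,J)$, and number both $I$ and $J$ starting from their common end. Say that $Z$ \emph{separates} $(u,v)$ if $u\in Z$ and $v\notin Z$. Let $A(i,j)$ consist of the first $i$ terminals of $I$ and the first $j$ of $J$, and put
\[
\kappa(u,v)=\min\{\cut(A(i,j)):i\ge u,\ j<v\}.
\]
This is nondecreasing in the row $u$ and nonincreasing in the column $v$. Define $A'$ and $\kappa'$ in the same way, but with both numberings reversed and with all terminals outside $I\cup J$ included in $A'(i,j)$. The construction and claim below apply equally to $\kappa'$.

\smallskip\noindent\emph{Low and high rectangles.}
For a threshold $\theta>0$ we partition $I\times J$ recursively. Output the current rectangle as \emph{low} if $\kappa\le4\theta$ throughout it, and otherwise as \emph{high} if $\kappa>\theta$ throughout it. Otherwise call it \emph{active}. Take its middle row $u$, and split its columns into those with $\kappa(u,v)>\theta$ (left) and the rest (right). Output the right columns of the rows $\le u$ as low, and the left columns of the rows $\ge u$ as high. Recurse on the two remaining rectangles.

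The depth is $O(\log k)$. At each depth the rectangles have disjoint increasing row ranges and disjoint increasing column ranges. So the side lengths of the output rectangles sum to $O((|I|+|J|)\log k)$. All pairs in a low rectangle are separated by one interval of cut value at most $4\theta$, namely a minimizer for its last row and first column.

\smallskip\noindent\emph{Claim.} An interval $Z$ separates pairs in only $O((1+\cut(Z)/\theta)\log k)$ of the output rectangles.

Each active rectangle accounts for at most four outputs. So it suffices to show that $h=O(1+\cut(Z)/\theta)$, where $P_1,\dots,P_h$ are the active rectangles of one depth, in order, that contain a separated pair. Both $Z\cap I$ and $J\setminus Z$ are contiguous. Thus $Z$ contains all rows, and no column, between $P_1$ and $P_h$.

Let $g_t$ be the pair in the last row and first column of $P_t$, so $\kappa(g_t)>4\theta$. The opposite corner of $P_t$ is separated by some $A_t=A(i_t,j_t)$ with $\cut(A_t)\le\theta$. This set separates neither $g_{t+1}$ nor $g_{t-1}$. Hence $i_t$ is less than the last row of $P_{t+1}$, and $j_t$ is at least the first column of $P_{t-1}$.

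For $3\le t\le h-4$ it follows that $A_t\subset A_{t+2}$, that their difference lies between $P_1$ and $P_h$, and that it contains both terminals of $g_{t+1}$. So $(Z\cap A_{t+2})\cup A_t=A(i_{t+2},j_t)$, which separates $g_{t+1}$. By submodularity,
\[
\cut(Z\cap A_{t+2})\ge\cut(Z\cap A_t)+\cut(A(i_{t+2},j_t))-\cut(A_t)\ge\cut(Z\cap A_t)+3\theta.
\]
Also $\cut(Z\cap A_t)\le\cut(Z)+\theta$ for every $t$. Summing over odd $t$ proves the claim.

\smallskip\noindent\emph{The network.}
Let $\theta$ range over the $O(\lambda)$ powers of two from $1$ to twice the largest entry. A \emph{hub} is a nonempty intersection of a low rectangle for $\kappa$ or $\kappa'$ at threshold $\theta$, a high rectangle for $\kappa$ at $\theta/8$, and a high rectangle for $\kappa'$ at $\theta/8$. Every pair with $\theta/2<\min\{\kappa,\kappa'\}\le\theta$ lies in such a hub. By the claim, each low rectangle contains $O(\log^2k)$ hubs. They are found by descending the other two recursions.

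For each hub, build a balanced binary tree on its rows, directed towards the root, and one on its columns, directed away from the root. The leaves are the terminals themselves, and the two roots are joined through a new node. The arc leaving the tree node for a set $I'$ of rows has capacity
\[
\min\bigl(\{4\theta\}\cup\{\cut(Z):Z\text{ an interval},\ I'\subseteq Z,\ Z\cap J=\emptyset\}\bigr).
\]
The arc entering the node for a set $J'$ of columns is defined likewise, using the intervals with $I\subseteq Z$ and $Z\cap J'=\emptyset$. These minima, and $\kappa$ and $\kappa'$, are queries of type (M1). Over all $(I,J)$ and $\theta$, the size and time are $k\lambda^{O(1)}$.

Decompose a residual flow into paths between terminals, discarding cycles. The paths whose ends are separated by $Z$ carry at most $\cut(Z)$ in total. In particular, none joins a pair with $\min\{\kappa,\kappa'\}=0$. Send each path through a hub that contains its pair. A hub then carries at most $4\theta$, and all its other capacities are respected by their definition.

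Conversely, let an interval $Z$ separate a pair of some hub. There are three cases. If $Z$ is a set $A(i,j)$ or $A'(i,j)$, then $\cut(Z)>\theta/8$. If $Z\cap J=\emptyset$, then the hub's rows in $Z$ form $O(\log k)$ tree nodes, each with outgoing capacity at most $\cut(Z)$. If $I\subseteq Z$, the symmetric statement holds for its columns outside $Z$. In every case the hub carries $O(\min\{\theta,\cut(Z)\}\log k)$ out of $Z$.

By the claim there are $O((1+\cut(Z)/\theta)\log^3k)$ such hubs for each $(I,J)$ and $\theta$. Together they carry $O(\cut(Z)\log^4k)$. Only $O(\log k)$ pairs $(I,J)$ contain a separated pair, and there are $O(\lambda)$ thresholds. This gives $\alpha=O(\lambda\log^5k)$.
\end{proof}

\paragraph{A minimum-cost formulation.}
Let $W$ be the set of midpoints shared by two parts. We choose boundary vectors of the parts, together denoted $x$, to minimize
\[
\Phi(x)=\sum_{m\in W}w(m)\,\bigl|\beta(m)-x_e-x_{e'}\bigr|+\gamma\cdot x,
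\]
where $e,e'$ are the copies of $m$. The weights $w(m)$ are $2N^2,4N^2,6N^2,\dots$ in any order.

The vector $\gamma$ breaks ties by enclosed area, in the manner of~\cite{BTV}. Take a spanning tree, rooted at $p_0$, of the graph formed by the boundaries of the parts. For one copy $e$ of each tree edge let $\gamma_e$ be plus or minus the number of vertices below it, and let all other entries be zero. Choose the signs so that $\gamma\cdot\partial\phi=\sum_p(\phi(p)-\phi(p_0))$. Then $\sum|\gamma_e|\le N^2$.

This is a minimum-cost flow problem with integer data. Add a node $z$ to the network of $X$. Join it by uncapacitated arcs in both directions to each $m\in W$, at cost $w(m)$, and to each terminal of $X$, at cost zero. Let $f^*$ be an integral optimum and $x^*$ its vector.

Fix $\beta'(m)=x^*_e+x^*_{e'}$. Any path excluded by the hypothesis of Lemma~\ref{lem:settled} would close through $z$ to a residual cycle of cost at most $-2N^2+N^2<0$. So these balances settle $X$, and it remains to find $x^*$.

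Every simple cycle that changes $x$ has nonzero cost. If it uses an arc between $z$ and $W$, its two arcs at $z$ contribute at least $2N^2$ in absolute value, and $\gamma$ contributes at most $N^2$. Otherwise, with $z$ drawn outside $X$, it is a simple closed curve. It changes $x$ by $\pm\partial\phi$, where $\phi$ is the indicator of the side not containing $p_0$, and so $\gamma\cdot\partial\phi\ne0$.

The difference between any feasible flow and $f^*$ is a conformal sum of simple cycles residual for $f^*$. These have nonnegative integer costs, and those that change $x$ cost at least one. Therefore
\begin{equation}\label{eq:sharp}
\|x-x^*\|_\infty\le\Phi(x)-\Phi(x^*)
\end{equation}
for every choice $x$ of boundary vectors.

\paragraph{Iteration.}
Start with the vectors at which the descriptions are based. We keep $x$ on the grid $\frac1\Delta\mathbb Z$, where $\Delta$ is a large fixed power of $nU$. In each round, base the descriptions at $x$ and replace each part by the network of Lemma~\ref{lem:sparse}, with capacities rounded down to the grid. Minimize $\Phi(x+y)$ over flows in these networks by Theorem~\ref{thm:wice}, and replace $x$ by $x+y$. The instance has $N'=N\lambda^{O(1)}$ arcs. Its numbers, with infinite capacities suitably truncated, are $(nU)^{O(1)}$ after scaling by $\Delta$.

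Without the rounding, $y=(x^*-x)/\alpha$ would be available, and by convexity it would multiply the gap $\Phi(x)-\Phi(x^*)$ by at most $1-1/\alpha$. Decompose this change conformally into at most $N'$ simple cycles, and round their amounts down to the grid. The result respects the rounded capacities. Each cycle has cost $O(N^3)$ in absolute value, so we lose $O(N'N^3/\Delta)$.

The initial gap is $(nU)^{O(1)}$. After $O(\alpha\lambda)$ rounds it is therefore at most $1/4+O(\alpha N'N^3/\Delta)<1/2$. By~\eqref{eq:sharp}, rounding $x$ to the nearest integers gives $x^*$. The expected time is $N\lambda^{O(1)}$.

\subsection{Describe}
The following lemma uses \textsc{Merge} to compute distances. Its treatment of two faces is a variant of an argument of Mozes and Wulff-Nilsen~\cite{MW}.

\begin{lemma}\label{lem:region}
Let a connected simple plane graph have $O(K)$ edges and $O(\sqrt K)$ marked vertices on $O(1)$ faces. Let each dart have a nonnegative integer length that is either $(KU)^{O(1)}$ or equal to a given larger number $L'$, exceeding $K^2$ times all the other lengths. In $O(K+K(\log K)/B^2)$ time we can compute $O(1)$ planar matrices, on $O(\sqrt K)$ copies of the marked vertices, such that the least entry between copies of $u$ and $v$ is the distance from $u$ to $v$.
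\end{lemma}
\begin{proof}
Represent the marked vertices on each face by pendant copies, attached with length zero.

Suppose first that there is one face. Using darts of length $L'$, join the copies in a cycle and extend the graph to a triangulation of size $O(K)$ in which that cycle bounds a disc containing the graph. Temporarily replace $L'$ by $L$, one more than the sum of all other lengths. Shortest paths then minimize the number of long darts first, so a distance $aL+r$ with $0\le r<L$ corresponds to $aL'+r$.

Take the lengths as capacities, with all supplies zero. Run \textsc{Hierarchy} on the disc and \textsc{Merge} at every node. The zero flow is always available, so all balances are zero, and the boundary vectors are the $\partial\phi$ for which $\phi$ respects the lengths. The distance from $p$ to $q$ is thus $M[p,q]$ plus the sum of $x^0$ between $p$ and $q$. All numbers are short, and the time is as claimed.

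For paths from one face to another, view the graph as drawn in an annulus with the pendant copies on its two rims. In linear time~\cite{HKRS}, compute a shortest-path tree from a copy on the first rim. Let $Q_v$ be its path to the copy $v$ on the second rim, and fix one such path $Q$. The lifts of $Q$ cut the universal cover of the annulus into strips. Since tree paths do not cross, each lift of $Q_v$ lies in one closed strip.

From any $u$ on the first rim, some shortest path to $v$ follows $Q_v$ after first meeting it. Its lift lies between two consecutive lifts of $Q_v$, and hence in two consecutive strips. Two consecutive strips form a plane graph of size $O(K)$ with all pendant copies on its outer face, and its paths project to walks of the same length. Apply the one-face case to it, for each ordered pair of faces.
\end{proof}

By Lemma~\ref{lem:glue}, \textsc{Describe} needs the distances between the ports of $X$ in the union $D$ of the cliques of its parts. For a triangle we may use its sides, with the residual capacities as lengths, in place of its clique.

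Replace the outside of $X$, and each of the $c_X$ discs, by a single vertex adjacent to all its ports. This gives a triangulation of size $O(n_X+d_X)$. Compute a $K$-division of it. Call a region \emph{dirty} if it owns a new triangle or a triangle with a heavy edge, and \emph{clean} otherwise. There are $O(d_X)$ dirty regions. Each port of $X$ or of one of the $c_X$ discs lies in a dirty region, so it is a boundary vertex of any clean region that contains it.

In a clean region, give each dart the least length assigned to it by the region's own triangles. If there is none, give it a length $L'=(nKU)^{O(1)}$ far above all distances in $D$. Apply Lemma~\ref{lem:region} with the boundary vertices marked.

Now take the resulting matrices, with copies tied to their originals by zero-length arcs. Add the arcs of the original triangles in dirty regions, and all arcs of the $c_X$ cliques. This digraph has the same distances between ports of $X$ as $D$. Its size, in the sense of (M2), is $O(n_X/\sqrt K+Kd_X)$. Running (M2) from each of the at most $\omega$ ports of $X$ gives the matrix. Together with the work on the $O(1+(n_X+d_X)/K)$ regions, this proves~\eqref{eq:describe}.

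\medskip
The remaining bottleneck is the work of \textsc{Merge} at the $O(\log\lambda)$ smallest scales. It is not reduced by packing when a capacity has $\Theta(\log n)$ bits, and we do not know whether linear time is possible for all polynomial capacities. Integrality is used only in \textsc{Settle} and for packing. With real capacities, calling \textsc{Merge} at every node gives only $O(n\log n)$ time.

\end{document}
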